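\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Af}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\dv}{\operatorname{div}}

\title[Finite groups of maximal rank on affine varieties]
{Linearization of finite group actions of maximal rank and a characterization of affine space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14R20, 14R10, 57S17}

\begin{document}

\begin{abstract}
We prove that an effective algebraic action of a finite group on the complex affine space $\Af^n$ is linearizable as soon as the group contains $(\ZZ/r)^n$ for some $r\geq 2n$. We also prove that $\Af^n$ is the only smooth affine $n$-dimensional variety with nonzero Euler characteristic on which $(\ZZ/r)^n$ acts effectively for arbitrarily large $r$. The proofs combine bounds on fixed points and stabilizers of large $p$-groups with an inequality of Mason--Stothers type.
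\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

A theorem of Bia{\l}ynicki-Birula \cite{BB} says that an effective action of the torus $(\CC^*)^n$ on $\Af^n$ is linear in suitable polynomial coordinates. The purpose of this paper is to show that one finite subgroup of the torus already forces this conclusion, and that sufficiently large finite subgroups even determine the variety on which they act.

Varieties are irreducible and, unless we say otherwise, defined over $\CC$. Their dimension $n$ is positive in the statements below. Group actions are algebraic, and homology refers to the classical topology. An action on $\Af^n$ is \emph{linearizable} if it is conjugate in $\Aut(\Af^n)$ to a linear action. Reductive groups need not be connected, so they include all finite groups.

\begin{theorem}\label{thm:linear}
Let a reductive group $G$ act effectively on $\Af^n$. If $G$ has a subgroup isomorphic to $(\ZZ/r)^n$ for some $r\geq 2n$, then the action is linearizable.
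\end{theorem}

For example, every effective action of $(\ZZ/6)^3$ or $(\ZZ/7)^3$ on $\Af^3$ is linearizable. The next two theorems do not assume that the variety is an affine space.

\begin{theorem}\label{thm:char}
Let $X$ be a smooth affine variety of dimension $n$ with $\chi(X)\neq0$. There is a constant $C$, depending only on $X$, such that if $(\ZZ/r)^n$ acts effectively on $X$ for some $r\geq C$, then $X\cong\Af^n$.
\end{theorem}

The torus, projective space and the singular affine toric varieties with a fixed point show that no hypothesis on $X$ can be dropped. The hypersurfaces $z^2=1+x_1^r+\dots+x_n^r$, with $r\geq3$, show that $C$ cannot be chosen in terms of $n$ alone. For the varieties that occur in the cancellation problem, however, the constant is explicit.

\begin{theorem}\label{thm:dominated}
Let $X$ be a smooth affine variety of dimension $n$ with the integral homology of a point, and suppose that there is a dominant morphism $\Af^N\to X$. If $(\ZZ/r)^n$ acts effectively on $X$ for some $r\geq2n$, then $X$ is equivariantly isomorphic to a linear representation.
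\end{theorem}

The hypotheses on $X$ hold when $X\times\Af^m\cong\Af^{n+m}$, and more generally when $X$ is a retract of an affine space. We record two consequences of the theorems above.

\begin{corollary}\label{cor:dichotomy}
For each $n$ there is a constant $C$ such that every finite subgroup of $\Aut(\Af^n)$ which is not linearizable has an abelian subgroup of index at most $C$ generated by $n-1$ elements.
\end{corollary}

\begin{corollary}\label{cor:aut}
Let $k$ be an algebraically closed field of characteristic zero, and let $X$ be a smooth affine variety over $k$ with $\dim X\leq n$ and nonzero \'etale Euler characteristic. If $\Aut(X)$ contains $(\QQ/\ZZ)^n$, then $X\cong\Af^n_k$. This applies in particular if $\Aut(\Af^n_k)$ embeds in $\Aut(X)$ as an abstract group.
\end{corollary}

\subsection{The linearization problem}

The question of which reductive group actions on $\Af^n$ are linearizable is one of the basic problems of affine algebraic geometry; see \cite{Kr}. All of them are when $n\leq2$, and all effective actions of infinite reductive groups are when $n=3$ (see \cite{KR} and the references there). Bia{\l}ynicki-Birula treated tori of dimension $n$ and $n-1$, and Popov \cite{Po} extended his results to certain disconnected groups. The first nonlinearizable actions were found by Schwarz \cite{Sch}. There are also examples with finite nonabelian groups \cite{MMP}, including an action of $S_3$ on $\Af^4$ \cite{FMJ}.

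The positive results just mentioned for $n\geq3$ concern groups of positive dimension. We know of no earlier theorem, in any dimension $n\geq3$, that deduces the linearizability of a nontrivial finite group from its isomorphism type.

The groups $(\ZZ/p)^n$ have been studied through their centralizers by Kraft and Stampfli \cite{KS} and by Kraft, Regeta and van Santen \cite{KRS}. The latter paper, which is the closest to ours, proves that the identity component of the centralizer is a torus. It does not show that this torus has dimension $n$, which would amount to linearization. Birational results for abelian groups of maximal rank and very large exponent were obtained with the minimal model program by Xu \cite{Xu} and Moraga \cite{Mo}.

Theorem \ref{thm:linear} settles the problem for groups containing $(\ZZ/r)^n$ with $r\geq 2n$. We do not know whether the bound $2n$ can be lowered, and our method does not reach abelian groups of rank less than $n$.

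\subsection{Maximal discrete symmetry}

Mundet i Riera \cite{M3} asked whether a closed $n$-manifold on which $(\ZZ/r)^n$ acts effectively for arbitrarily large $r$ must be a torus, and he raised a similar question for Hamiltonian actions and toric manifolds. Theorem \ref{thm:char} solves the corresponding problem for smooth affine varieties with $\chi\neq0$.

Earlier characterizations of $\Af^n$ by its automorphisms use the whole group. In \cite{KRS} it is shown that a smooth quasi-projective complex variety $X$ of dimension $n$ with $\chi(X)\neq0$, finite Picard group and $\Aut(X)\cong\Aut(\Af^n)$ is isomorphic to $\Af^n$. Cantat, Regeta and Xie \cite{CRX} proved that, over an uncountable algebraically closed field, $\Aut(X)\cong\Aut(\Af^n)$ suffices for any connected affine $X$. Corollary \ref{cor:aut} makes assumptions on $X$ that \cite{CRX} does not. On the other hand, it only needs an embedding of a torsion group, and it holds over $\overline{\QQ}$.

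\subsection{Some tools}

Our starting point is the method of Mundet i Riera \cite{M2}. One replaces a large group by a $p$-subgroup, passes to a subgroup of bounded index that has a fixed point and few stabilizers, and studies the linear model at the fixed point. In \cite{M2} this gives information on the group. We use it to reconstruct the variety.

The two inputs from that method are the following. The first is \cite[Lemma 2.1]{M2}, with the bound given in its proof, which rests on a result of Ye. The second is part of \cite[Theorem 1.3]{CMPS}. Both hold for continuous actions on manifolds with finitely generated homology.

\begin{theorem}\label{thm:tools}
Let $X$ be a smooth variety. There is a constant $C$ such that the following holds for every prime $p$ and every finite $p$-group $P$ acting on $X$.
\begin{enumerate}
\item If $\chi(X)\neq0$, then a subgroup of $P$ of index at most $|\chi(X)|$ fixes a point.
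\item Some subgroup of $P$ of index at most $C$ has at most $C$ different stabilizers on $X$.
\end{enumerate}
\end{theorem}

We also use some classical facts. A finite group action on a smooth variety is linear in suitable analytic coordinates near a fixed point. Hence its fixed point set is smooth, and the tangent representation is faithful if the action is effective. A smooth affine variety $W$ has no homology in degrees above $\dim W$, and the complement of a hypersurface in $W$ is affine.

When a prime $p$ is understood we put $\beta(W)=\dim H_*(W;\FF_p)$, and we call $W$ \emph{$p$-acyclic} if $\beta(W)=1$. By Smith theory \cite{Br}, if a $p$-group $P$ acts on $W$ then $\beta(W^P)\leq\beta(W)$, and $W^P$ is $p$-acyclic if $W$ is.

If $D=\bigcup D_i$ is a simple normal crossing divisor in a smooth variety $W$ and $D_I=\bigcap_{i\in I}D_i$, with $D_\emptyset=W$, then there is a Leray spectral sequence
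\begin{equation}\label{eq:leray}
E_2^{a,b}=\bigoplus_{|I|=b}H^a(D_I)\ \Longrightarrow\ H^{a+b}(W\setminus D).
\end{equation}

Finally we need a well known lemma (compare \cite{Fu}).

\begin{lemma}\label{lem:ufd}
Let $X$ be a smooth affine variety with $H^1(X;\ZZ)=H^2(X;\ZZ)=0$. Then $\OO(X)$ is factorial and its units are constant.
\end{lemma}

\begin{proof}
Choose a smooth projective compactification $\overline X$ with boundary components $B_i$. The exact sequence
$$0\to H^1(\overline X)\to H^1(X)\to\textstyle\bigoplus_i\ZZ B_i\to H^2(\overline X)\to H^2(X)$$
shows that $H^1(\overline X;\ZZ)=0$ and that the classes of the $B_i$ are a basis of $H^2(\overline X;\ZZ)$. So they are a basis of $\Pic\overline X$, which gives both assertions.
\end{proof}

\subsection{Contents}

In Section \ref{s:acyclic} we show that a large $p$-group of maximal rank with a fixed point can only act on a $p$-acyclic affine variety. In Section \ref{s:linearizing} we show that the equations of the reflection hypersurfaces through the fixed point are global coordinates. Section \ref{s:proofs} contains the proofs of the results stated above.

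\section{Acyclicity from large group actions}\label{s:acyclic}

In this section $q$ is a power of a prime $p$, and homology and cohomology have coefficients in $\FF_p$. The first lemma belongs to the circle of ideas of Carlsson \cite{Ca} on free complexes. Commutative algebra is used in a related way in \cite{M4}.

\begin{lemma}\label{lem:free}
Given $m$ and $b$, the following holds for all large enough $q$. Let $(\ZZ/q)^m$ act freely on a smooth affine variety $W$ with $\dim W\leq m$ and $\beta(W)\leq b$. Then:
\begin{enumerate}
\item $H_m(W)\neq0$;
\item every continuous equivariant map $(S^1)^m\to W$, where the group acts on $(S^1)^m$ by translations through $\mu_q^m$, induces an isomorphism in homology.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $m\geq1$. The group algebra is the local ring
$$\Lambda=\FF_p[t_1,\dots,t_m]/(t_1^q,\dots,t_m^q).$$
The chain complex of $W$ is homotopy equivalent to a finite complex $C$ of finitely generated free $\Lambda$-modules which is minimal, meaning that the entries of its differentials lie in the maximal ideal. The socle of the highest nonzero term of $C$ consists of cycles, so the homology in that degree is nonzero. Thus $C$ is concentrated in degrees $0,\dots,m$, and (1) is equivalent to $C_m\neq0$.

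For $1\leq s\leq q$ let $\Lambda_s=\Lambda/(t_1^s,\dots,t_m^s)$. Tensoring the periodic resolutions in one variable gives a free resolution of $\Lambda_s$ over $\Lambda$ of rank at most $\binom{i+m-1}{i}$ in degree $i$. The spectral sequence $\Tor_i^\Lambda(H_j(C),\Lambda_s)\Rightarrow H_{i+j}(C\otimes\Lambda_s)$ therefore yields
\begin{equation}\label{eq:bounded}
\dim H_*(C\otimes\Lambda_s)\leq b',
\end{equation}
where $b'$ depends only on $m$ and $b$. The case $s=1$ bounds the ranks of the modules $C_j$.

Suppose that there is a sequence of counterexamples with $q\to\infty$. We may assume that the ranks of the $C_j$ are constant along the sequence. Fix a nonprincipal ultrafilter, let $k$ be the ultraproduct of the fields $\FF_p$, and put $S=k[[t_1,\dots,t_m]]$ and $S_s=S/(t_1^s,\dots,t_m^s)$. Taking ultraproducts of the coefficients of the differentials, we obtain a minimal free complex $F$ over $S$ in degrees $0,\dots,m$. For each $s$, the complex $F\otimes S_s$ is the ultraproduct of the complexes $C\otimes\Lambda_s$, so it satisfies \eqref{eq:bounded}. Since $W$ is connected, $H_0(F)\otimes S_s=k$ for all $s$, and hence $H_0(F)=k$.

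We claim that each $H_j(F)$ has finite length. Assume this in degrees $i<j$. The Koszul resolution of $S_s$ bounds $\dim\Tor^S_*(H_i(F),S_s)$ independently of $s$ for $i<j$. By the spectral sequence for $F\otimes S_s$, the dimension of $H_j(F)\otimes S_s$ is then bounded independently of $s$. The claim follows from Nakayama's lemma.

The acyclicity lemma of Peskine and Szpiro \cite{PS} implies the following: over a local ring of depth $m$, a complex of finite free modules in degrees $0,\dots,m$ whose homology has finite length is exact in positive degrees. So $F$ is a minimal free resolution of $k$, and $F_m$ has rank one. This proves (1) for almost all terms of the sequence.

A map as in (2) induces a chain map $C'\to C$ which is an isomorphism on $H_0$, where $C'$ is the minimal complex of $(S^1)^m$. The preceding argument also applies to $C'$. In the limit we get a map of minimal free resolutions of $k$ lifting an isomorphism, and such a map is an isomorphism. Its matrices are thus invertible modulo the maximal ideal, so $C'\to C$ is an isomorphism for almost all terms. This is a contradiction.
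\end{proof}

\begin{theorem}\label{thm:acyclic}
Let $X$ be a smooth affine variety of dimension $n$. If $q$ is large enough in terms of $X$, and $A=(\ZZ/q)^n$ acts effectively on $X$ with a fixed point $o$, then $X$ is $p$-acyclic.
\end{theorem}

\begin{proof}
In this proof, \emph{bounded} means bounded in terms of $X$ only. Let $E\cong(\ZZ/p)^n$ be the $p$-torsion subgroup of $A$. A \emph{stratum} is a connected component of the fixed point set of a subgroup of $E$. For a stratum $W$, let $E_W\leq E$ be the subgroup fixing $W$ pointwise. Then $E_W$ is the stabilizer of a general point of $W$, and $W$ is a component of $X^{E_W}$.

\smallskip
\noindent\emph{Step 1. There are boundedly many strata.}
Let $C$ be as in Theorem \ref{thm:tools}. If $p>C$, then $E$ has at most $C$ stabilizers. If $p\leq C$, then $|E|$ is bounded. By Smith theory, the number of strata and the numbers $\beta(W)$ are therefore bounded.

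A subgroup of $A$ of bounded index $p^a$ preserves every stratum, and it contains $p^aA$. Replacing $A$ by $p^aA$ does not change $E$ when $q$ is large. So we may assume that $A$ preserves every stratum.

For each stratum $W$ choose a subgroup $A_W\leq A$ isomorphic to a power of $\ZZ/q$ whose $p$-torsion subgroup is a complement to $E_W$ in $E$. It acts freely on
$$W^\circ=\{x\in W\mid E_x=E_W\}.$$

\smallskip
\noindent\emph{Step 2. The local structure.}
Let $W$ be a minimal stratum and let $l$ be the rank of $E_W$. Then $W^\circ=W$. Since $E_W$ acts faithfully on the normal space, $\dim W\leq n-l$. Lemma \ref{lem:free}(1), applied to $A_W\cong(\ZZ/q)^{n-l}$, gives $\dim W=n-l$. Thus, near any point of $W$, the action of $E_W$ is the standard action of $\mu_p^l$ on $\CC^l\times\CC^{n-l}$.

Every stratum contains a minimal one. Reading it in this chart, we see that the rank of $E_W$ equals the codimension of $W$ for every stratum $W$. Consequently the action of $E_x$ is standard near every $x\in X$.

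It follows that, for a stratum $W$ of dimension $m$, the set $W\setminus W^\circ$ is a simple normal crossing divisor in $W$ whose components are strata. Hence $W^\circ$ is affine, and $\beta(W^\circ)$ is bounded by \eqref{eq:leray}. Lemma \ref{lem:free}(1) gives
\begin{equation}\label{eq:top}
H_m(W^\circ)\neq0.
\end{equation}

Let $B$ be a polydisc around $o$ on which $A$ acts as $\mu_q^n$. The strata meeting $B$ contain $o$ and meet $B$ in coordinate subspaces. For such a stratum $W$ we can take $A_W$ to be the corresponding product of factors of $\mu_q^n$. Then $B\cap W^\circ$ retracts onto an invariant torus $(S^1)^m$. By Lemma \ref{lem:free}(2), the inclusion $B\cap W^\circ\to W^\circ$ is a homology equivalence.

\smallskip
\noindent\emph{Step 3. Every stratum $W$ containing $o$ is $p$-acyclic.}
We use induction on $m=\dim W$, the case $m=0$ being clear. Let $W_1,\dots,W_m$ be the components of $W\setminus W^\circ$ containing $o$. Let $\Delta$ be their union and $\Delta'$ the union of the other components.

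Each $W_i$ is $p$-acyclic by induction. So for any $E'\leq E$ the set $W_i^{E'}$ is connected, and it contains $o$. Hence any stratum that meets $W_i$ contains $o$. It follows that $\Delta\cap\Delta'=\emptyset$. It also follows that every intersection $W_I$ of one or more of the $W_i$ is a single stratum through $o$, and so is $p$-acyclic.

By Poincar\'e duality, the open inclusions $B\cap W_I\to W_I$ and $B\cap W^\circ\to W^\circ$ induce isomorphisms in cohomology with compact supports. By Mayer--Vietoris, so does $B\cap\Delta\to\Delta$. Put $W'=W\setminus\Delta'=W^\circ\cup\Delta$. By the five lemma, $B\cap W\to W'$ induces an isomorphism as well. Therefore $W'$ is $p$-acyclic.

Suppose that $\Delta'$ has a component $Z$. Removing the other components of $\Delta'$ from $W$ leaves the affine variety $W''=W'\cup Z^\circ$. In the Gysin sequence
$$H_{m+1}(W'')\to H_{m-1}(Z^\circ)\to H_m(W')$$
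both outer terms vanish. This contradicts \eqref{eq:top} for $Z$. Hence $W=W'$ is $p$-acyclic.

The case $W=X$ is the theorem.
\end{proof}

\section{From local to global linearization}\label{s:linearizing}

Throughout this section $X$ is a smooth affine variety of dimension $n$, $R=\OO(X)$, and $K$ is the field of fractions of $R$.

\subsection{Degree functions}

Let $c\geq-1$ be an integer. A \emph{degree function of defect $c$} is a map $\deg:R\setminus\{0\}\to\ZZ_{\geq0}$ which is additive on products, is positive on nonunits, and has the following property. If $l\geq 1$, $h_1,\dots,h_l\in R$, and the form $dh_1\wedge\dots\wedge dh_l$ is nonzero and divisible by $u\in R$, then
\begin{equation}\label{eq:abc}
\deg u\leq\deg h_1+\dots+\deg h_l+c.
\end{equation}
This is the Wronskian estimate behind the Mason--Stothers theorem. That theorem is a familiar tool in the study of locally nilpotent derivations; see \cite{Fr}.

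\begin{lemma}\label{lem:degree}
A degree function of some defect exists on $X$. If $\phi:\Af^N\to X$ is dominant, then the degree of the polynomial $h\circ\phi$ is a degree function of defect $-1$.
\end{lemma}

\begin{proof}
In the second case, the pullback of $dh_1\wedge\dots\wedge dh_l$ is nonzero. Its coefficients are polynomials of degree at most $\sum\deg h_i-l$, and they are divisible by $u\circ\phi$.

In general, choose a smooth projective compactification $\overline X$ with simple normal crossing boundary $B$, and an ample divisor $H$. Write $\dv_{\overline X}h=Z_h+B_h$, where $Z_h$ is the closure of $\dv_Xh$ and $B_h$ is supported on $B$. Define
$$\deg h=Z_h\cdot H^{n-1}=-B_h\cdot H^{n-1}.$$
At the generic point of a component of $B$, the form $dh/h$ is a section of $\Omega^1(\log B)$. So a form as in \eqref{eq:abc} defines a nonzero map
$$\OO\big(Z_u+B_{h_1}+\dots+B_{h_l}\big)\to\Omega^l_{\overline X}(\log B).$$
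Choose $a>0$ such that each $\Omega^l_{\overline X}(\log B)$ embeds in a direct sum of copies of $\OO(aH)$. Then \eqref{eq:abc} holds with $c=aH^n$.
\end{proof}

\subsection{The reflection hypersurfaces}\label{ss:setting}

For the rest of the section we make the following assumptions.
\begin{itemize}
\item $R$ is factorial and its units are constant.
\item $\deg$ is a degree function of defect $c$, and $r\geq2n+2c+2$.
\item $A\cong(\ZZ/r)^n$ acts effectively on $X$ with a fixed point $o$.
\end{itemize}

The weights of $T_oX$ generate the character group of $A$, so they form a basis of it over $\ZZ/r$. They identify $A$ with $\mu_r^n$. Let $A_i$ be the $i$-th factor and let $D_i$ be the component of $X^{A_i}$ through $o$. This is a smooth invariant hypersurface. Let $f_i\in R$ be a prime element defining it.

Since units are constant, $f_i$ is a semi-invariant. Looking at $df_i(o)$ we find that $f_i(a\cdot x)=a_if_i(x)$ for $a=(a_1,\dots,a_n)\in A$. The morphism
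$$f=(f_1,\dots,f_n):X\to\Af^n$$
is thus equivariant, and it is \'etale at $o$.

If $0\neq h\in K$ has weight $m$ under $A_i$, then the order of $h$ along $D_i$ is congruent to $m$ modulo $r$, because $A_i$ fixes $D_i$ pointwise. In particular, every semi-invariant in $R$ is the product of a monomial in the $f_i$ and an element of $R^A$.

Let $\partial_i=\partial/\partial f_i$. These are commuting derivations of $K$, and they preserve the local ring at $o$. Put $d_i=\deg f_i\geq1$. For $I\subseteq\{1,\dots,n\}$ put $d_I=\sum_{i\in I}d_i$ and $\omega_I=\bigwedge_{i\in I}df_i$.

\begin{lemma}\label{lem:dependence}
Let $h\in R^A$, let $I=\{i\mid\partial_ih\neq0\}$, and let $j\in I$. Then $\partial_jh$ vanishes to order at least $r-1$ along $D_j$, and
$$r\,d_j\leq\deg h+d_I+c.$$
\end{lemma}

\begin{proof}
The function $\partial_jh$ is regular at $o\in D_j$ and has weight $-1$ under $A_j$. This gives the first assertion. The regular form $dh\wedge\omega_{I\setminus\{j\}}=\pm(\partial_jh)\,\omega_I$ is therefore nonzero and divisible by $f_j^{r-1}$. Now apply \eqref{eq:abc}.
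\end{proof}

\begin{theorem}\label{thm:birational}
The morphism $f$ is birational.
\end{theorem}

\begin{proof}
Number the $f_i$ so that $d_1\leq\dots\leq d_n$, and write $[j]=\{1,\dots,j\}$. Let
$$K_j=\{h\in K\mid\partial_ih=0\text{ for all }i>j\},\qquad R_j=R\cap K_j.$$
These are $A$-invariant, $K_n=K$ and $K_0=\CC$. We prove by descending induction that
\begin{itemize}
\item[$(*_j)$] $K_j$ is the field of fractions of $R_j$, and every divisor in $R$ of a nonzero element of $R_j$ belongs to $R_j$.
\end{itemize}
Along the way we show that $K_j=K_{j-1}(f_j)$, which implies the theorem. The statement $(*_n)$ is trivial. Assume $(*_j)$ for some $j\geq1$.

Write $\omega_{[j]}=J\eta$, where $J\in R$ and $\eta$ is a regular form with no zeros in codimension one. The divisor of $J$ is invariant and $J(o)\neq0$, so $J\in R^A$. By generic smoothness of $(f_1,\dots,f_j)$, some nonzero polynomial in $f_1,\dots,f_j$ vanishes wherever $\omega_{[j]}$ does. So $J$ divides a nonzero element of $R_j$, and hence $J\in R_j$.

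By \eqref{eq:abc} we have $\deg J\leq d_{[j]}+c$. If $\partial_jJ\neq0$, then Lemma \ref{lem:dependence} gives
$$r\,d_j\leq2d_{[j]}+2c\leq2n\,d_j+2c.$$
This is impossible, because $(r-2n)d_j\geq2c+2$. Therefore $J\in R_{j-1}$.

Consider the derivation $\partial=J\partial_j$ of $K_j$. For $h\in R_j$ we have
$$\omega_{[j-1]}\wedge dh=(\partial h)\,\eta.$$
The left side is regular and $\eta$ has no divisorial zeros, so $\partial h\in R$. Thus $\partial$ preserves $R_j$, and its kernel there is $R_{j-1}$. Moreover, if $\partial h\neq0$, then \eqref{eq:abc} gives
\begin{equation}\label{eq:partial}
\deg\partial h\leq\deg h+d_{[j-1]}+c.
\end{equation}

We claim that $\partial$ is locally nilpotent on $R_j$. The elements killed by some power of $\partial$ form a subalgebra $N\subseteq R_j$. It contains $f_1,\dots,f_j$, since $\partial f_j=J$ and $\partial J=0$. We show that every nonzero $h\in R_j^A$ lies in $N$, by induction on $\deg h$. This is clear if $\partial h=0$, and in particular if $\deg h=0$. Otherwise Lemma \ref{lem:dependence} gives $\partial h=f_j^{r-1}h'$ with $h'\in R_j$, and comparing weights shows that $h'$ is invariant. By \eqref{eq:partial},
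$$\deg h'\leq\deg h+c-(r-n)d_j<\deg h.$$
So $h'\in N$. Then $\partial h\in N$, and hence $h\in N$. Finally, by $(*_j)$, each semi-invariant in $R_j$ is the product of a monomial in $f_1,\dots,f_j$ and an element of $R_j^A$. The semi-invariants span $R_j$, so the claim is proved.

We now use two standard properties of a locally nilpotent derivation of a domain of characteristic zero \cite[Chapter 1]{Fr}. First, its kernel contains all divisors of its nonzero elements. Second, if $\partial s=J$ is a nonzero element of the kernel, then after inverting $J$ the domain is a polynomial ring in $s$ over the kernel. In our case the second property reads
$$R_j[1/J]=R_{j-1}[1/J][f_j].$$
So $K_j=\operatorname{Frac}(R_{j-1})(f_j)$, and the field of constants $K_{j-1}$ of $\partial_j$ on $K_j$ is $\operatorname{Frac}(R_{j-1})$. Together with the first property and $(*_j)$, this proves $(*_{j-1})$ and $K_j=K_{j-1}(f_j)$.
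\end{proof}

Passing from a birational morphism to an isomorphism requires topology.

\begin{theorem}\label{thm:iso}
Assume in addition that $X$ is $p$-acyclic for some prime $p$ dividing $r$. Then $f$ is an isomorphism.
\end{theorem}

\begin{proof}
Let $s_i\in A_i$ have order $p$. The set $X^{s_i}$ is smooth, connected and contains $D_i$, so it equals $D_i$. Every intersection $D_I$ is therefore the fixed point set of a $p$-group. It is $p$-acyclic, and hence rationally acyclic.

At a point of $D_I$, the covectors $df_i$ with $i\in I$ are nonzero and have distinct weights under $\prod_{i\in I}A_i$. So they are independent, and $D=\bigcup D_i$ has simple normal crossings. Let $U=X\setminus D$. By \eqref{eq:leray},
\begin{equation}\label{eq:betti}
\dim H^n(U;\CC)\leq1.
\end{equation}

Suppose that some $h\in R$ is not a polynomial in the $f_i$. By Theorem \ref{thm:birational} we may view $h$ as a rational function on $\Af^n$. It has a pole along some hypersurface $H=\{e=0\}$, where $e\in\CC[y_1,\dots,y_n]$ is irreducible.

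No prime divisor $Z$ of $X$ dominates $H$. Indeed, otherwise $\OO_{X,Z}$ would dominate the valuation ring $\OO_{\Af^n,H}$ of $K$, so the two rings would be equal; but only the first contains $h$. Since $f$ is \'etale at $o$, the divisor $D_i$ dominates $\{y_i=0\}$. So $H$ is not a coordinate hyperplane.

Choose a variable $y_j$ that occurs in $e$. The function $\lambda=(y_j/e)\,\partial e/\partial y_j$ is not constant, for otherwise $y_j$ would divide $e$. Consider the forms
$$\omega=\bigwedge_{i=1}^n\frac{df_i}{f_i},\qquad
\alpha=\bigwedge_{i\neq j}\frac{df_i}{f_i},\qquad
\gamma=\frac{d(e\circ f)}{e\circ f}\wedge\alpha=\pm(\lambda\circ f)\,\omega.$$
The forms $\omega$ and $\gamma$ are linearly independent, and $\omega$ and $\alpha$ are regular on $U$.

On $U$, the form $\gamma$ can only have simple poles along components $Z$ of $f^{-1}(H)$, and its residue along $Z$ is a multiple of $\alpha|_Z$. This restriction vanishes, because $\alpha$ is an $(n-1)$-form pulled back by $f$ and $\dim f(Z)\leq n-2$. So $\gamma$ is regular on $U$.

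Both $\omega$ and $\gamma$ are products of logarithmic differentials. They therefore have at most simple poles along the boundary of a smooth normal crossing compactification of $U$. By a theorem of Deligne \cite[\S3.2]{De}, the space of such forms injects into $H^n(U;\CC)$. This contradicts \eqref{eq:betti}. Hence $R=\CC[f_1,\dots,f_n]$.
\end{proof}

\section{Proofs of the theorems}\label{s:proofs}

\subsection{Proof of Theorem \ref{thm:dominated}}

Let $A=(\ZZ/r)^n$, let $p$ be a prime dividing $r$, and let $P$ be the Sylow $p$-subgroup of $A$. The set $X^P$ is $p$-acyclic, so it is nonempty and connected. At each of its points $P$ acts faithfully on the normal space. As $P$ has rank $n$, it follows that $X^P$ is a single point. This point is fixed by $A$.

By Lemmas \ref{lem:ufd} and \ref{lem:degree}, the assumptions of Subsection \ref{ss:setting} hold with $c=-1$. Theorem \ref{thm:iso} gives the result.

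\subsection{Proof of Theorem \ref{thm:linear}}

Let $A\leq G$ be isomorphic to $(\ZZ/r)^n$. As we have just seen, $R=\OO(\Af^n)=\CC[f_1,\dots,f_n]$, where the $f_i$ are the semi-invariants of Subsection \ref{ss:setting}. We must extend the linearization from $A$ to $G$.

Let $\deg$ be any degree function of defect $-1$, and let $h$ be an $A$-semi-invariant which involves $f_j$ and is not a scalar multiple of $f_j$. We claim that
\begin{equation}\label{eq:minimal}
\deg h>\deg f_j.
\end{equation}
If $f_j$ divides $h$, this is clear. Otherwise $h$ is divisible by an invariant $h'$ with $\partial_jh'\neq0$. Among the indices $i$ with $\partial_ih'\neq0$, choose one for which $d_i$ is largest. Lemma \ref{lem:dependence} gives $\deg h'\geq(r-n)d_i+1>d_j$, which proves the claim.

Now let $\deg$ be the usual degree. For each $g\in G$, the map $h\mapsto\deg(gh)$ is a degree function of defect $-1$. Define
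$$\delta(h)=\max_{g\in G}\deg(gh).$$
This is finite, because $Gh$ spans a finite dimensional space. Apply \eqref{eq:minimal} to the degree function given by an element $g$ with $\deg(gf_j)=\delta(f_j)$. We get $\delta(h)>\delta(f_j)$ for all $h$ as above.

Let $m_1<\dots<m_l$ be the values of $\delta$ on the $f_j$. Let $V_t$ be the span of the $f_j$ with $\delta(f_j)=m_t$, and let $S_t$ be the algebra generated by $V_1,\dots,V_t$, with $S_0=\CC$. The space $M_t=\{h\in R\mid\delta(h)\leq m_t\}$ is a finite dimensional $G$-module, so it is spanned by $A$-semi-invariants. By the previous paragraph,
$$M_t=(M_t\cap S_{t-1})\oplus V_t.$$
In particular $M_t$ generates $S_t$, so each $S_t$ is $G$-invariant.

Since $G$ is reductive, $M_t\cap S_{t-1}$ has a $G$-invariant complement $V_t'$ in $M_t$. It has a basis of elements $f_j+u_j$, where $\delta(f_j)=m_t$ and $u_j\in S_{t-1}$. These $n$ elements, taken over all $t$, arise from the $f_j$ by a triangular substitution. So they are coordinates on $\Af^n$, and $G$ acts linearly on their span $\bigoplus_tV_t'$.

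\subsection{Proof of Theorem \ref{thm:char}}

If $r$ is large, then it is divisible by a large prime power. By Theorem \ref{thm:tools}(1), we obtain a subgroup $A\cong(\ZZ/q)^n$ with a fixed point $o$, where $q$ is a power of a prime $p$ and tends to infinity with $r$. By Theorem \ref{thm:acyclic}, $X$ is $p$-acyclic when $r$ is large. In particular $X$ is rationally acyclic, $\chi(X)=1$, and $H_1(X;\ZZ)$ is finite.

Let $X'\to X$ be the universal abelian covering. It is a smooth affine variety which does not depend on the action. The action of $A$ lifts to an action on $X'$ fixing a chosen point over $o$. For $r$ large, Theorem \ref{thm:acyclic} applies to $X'$ too, and so
$$1=\chi(X')=|H_1(X;\ZZ)|\,\chi(X)=|H_1(X;\ZZ)|.$$
Thus $H_1(X;\ZZ)=0$. The group $H^2(X;\ZZ)$ is then finite and torsion free, so it vanishes as well. By Lemma \ref{lem:ufd}, $\OO(X)$ is factorial with constant units.

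By Lemma \ref{lem:degree}, $X$ has a degree function whose defect $c$ depends only on $X$. For $r$ large we have $q\geq2n+2c+2$. Theorem \ref{thm:iso}, applied to $A$, now gives $X\cong\Af^n$.

\subsection{Proof of Corollary \ref{cor:dichotomy}}

Let $G\leq\Aut(\Af^n)$ be finite. Diffeomorphism groups of acyclic manifolds have the Jordan property \cite{M1}, so $G$ has an abelian subgroup $A$ of index bounded in terms of $n$. Each Sylow subgroup of $A$ has a fixed point, and hence is generated by $n$ elements. So $A\cong\prod_{i=1}^n\ZZ/r_i$ with $r_1\mid r_2\mid\dots\mid r_n$.

If $r_1\geq2n$, then $G$ is linearizable by Theorem \ref{thm:linear}. Otherwise the product of the last $n-1$ factors has index less than $2n$ in $A$.

\subsection{Proof of Corollary \ref{cor:aut}}

The variety $X$ and the action of the countable group $(\QQ/\ZZ)^n$ are defined over a countable algebraically closed subfield $k_0\subseteq k$. Embed $k_0$ in $\CC$. The resulting complex variety $X_{\CC}$ has nonzero Euler characteristic.

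For a large prime $p$, the group $(\ZZ/p)^n$ fixes a point of $X_{\CC}$ by Theorem \ref{thm:tools}(1). Hence $\dim X=n$, and Theorem \ref{thm:char} gives $X_{\CC}\cong\Af^n$. Such an isomorphism is defined over a finitely generated $k_0$-algebra. It therefore specializes to an isomorphism over $k_0$, and so $X\cong\Af^n_k$.

\end{document}
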